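\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}[1]{\langle\kappa,#1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[On the precise deviations of the Riemann zeta function]{On the precise deviations of the Riemann\\ zeta function under the GUE hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

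\begin{document}

\begin{abstract}
We show that random matrix hypotheses on the zeros of the Riemann zeta function determine the fine distribution of its values on the critical line. Suppose that the rescaled ordinates at height $T$ approach the eigenangles of a Haar unitary matrix at a rate $(\log T)^{-c}$, with $c>0$ arbitrarily small. We prove that $\log\zeta(\frac12+\I t)$ is then distributed, up to a power of $\log T$, like the sum of two independent variables: the logarithm of a random Euler product and the logarithm of a characteristic polynomial. This gives precise large deviations, the local limit theorem, and the Keating--Snaith conjecture for all small complex exponents with non-negative real part. The arithmetic factor appears although the hypothesis does not mention the primes. Without any rate, we prove that Montgomery's pair correlation conjecture implies Ramachandra's conjecture that $\zeta(\frac12+\I\R)$ is dense in $\C$, and that the GUE hypothesis implies Selberg's conjecture that three quarters of the $a$-points lie to the left of the critical line. The Riemann hypothesis is not assumed.
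\end{abstract}

\maketitle
\tableofcontents

\section{Values and zeros of the Riemann \texorpdfstring{$\zeta$}{zeta}-function}

Random matrix theory makes two kinds of predictions about $\zeta$, one for the spacings of the zeros and one for the distribution of the values. This article deduces predictions of the second kind from those of the first. We describe the conjectures on the values in Subsection \ref{sub:values}, the hypotheses on the zeros in Subsection \ref{sub:zeros}, and the method in Subsection \ref{sub:method}. The theorems are stated in Subsection \ref{sub:results}.
\medskip

\noindent\textbf{Notation.} The variable $\tau$ is uniform on $[T,2T]$, with $T$ large, and
$$N=\log T\quad;\quad L=\log N\quad;\quad n=\lfloor N\rfloor\quad;\quad d=\frac{2\pi}{N}\quad;\quad M=\frac Td.$$
The non-trivial zeros are written $\rho=\frac12+b+\I\gamma$ and are listed with multiplicity. There are $(1+o(1))M$ of them with $\gamma\in[T,2T]$. With the usual determination of the logarithm, we set
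$$Y(t)=\log\zeta(\tfrac12+\I t)=X(t)+\I\pi S(t).$$
We have $\zeta(\frac12+\I t)=Z(t)\,\E^{-\I\theta(t)}$, where Hardy's function $Z$ is real. The number of ordinates in $(0,t]$ is $\mathcal N(t)=\theta(t)/\pi+1+S(t)$, and
\begin{equation}
\theta(\tau+hd)=\theta(\tau)+\pi h+O(|h|/N)\qquad(|h|\le N).\label{eq:theta}
\end{equation}
We refer to \cite{Tit86} for these and other standard facts. For $z\in\C^2$ and $w\in\C$, we put $\langle z,w\rangle=z_1\Re w+z_2\Im w$ and $z\cdot z=z_1^2+z_2^2$. The vector $\kappa=(\alpha,\beta)$ is always real. We write $A\lesssim B$ for $A=O(B)$, and $\gamma_E$ for Euler's constant.

\subsection{The Keating--Snaith model}\label{sub:values}
Let $U_m$ be Haar distributed on $\mathrm U(m)$, and let $G$ be the Barnes function. Keating and Snaith \cite{KS00} computed the Laplace transform of $\log\det(I-U_m)$. Their formula gives, locally uniformly for $\Re z_1>-1$,
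\begin{equation}
\esper\big[\E^{\langle z,\log\det(I-U_m)\rangle}\big]=m^{\frac{z\cdot z}4}\big(\Psi_U(z)+O(\tfrac1m)\big),\quad
\Psi_U(z)=\frac{G(1+\frac{z_1+\I z_2}2)\,G(1+\frac{z_1-\I z_2}2)}{G(1+z_1)}.\label{eq:KS}
\end{equation}
On the arithmetic side, let $(C_p)$ be independent uniform variables on the unit circle, indexed by the primes, and let $\chi_Q=-\sum_{p\le Q}\log(1-C_p/\sqrt p)$. By Mertens' theorem, locally uniformly on $\C^2$,
\begin{equation}
\esper\big[\E^{\langle z,\chi_Q\rangle}\big]=(\E^{\gamma_E}\log Q)^{\frac{z\cdot z}4}\big(\Psi_A(z)+O(\tfrac1{\log Q})\big),\label{eq:Euler}
\end{equation}
where
$$\Psi_A(z)=\prod_p\Big(1-\frac1p\Big)^{\frac{z\cdot z}4}\,\esper\big[\E^{-\langle z,\log(1-C_p/\sqrt p)\rangle}\big].$$
Set $\Psi=\Psi_A\Psi_U$. The Keating--Snaith conjecture asserts that $\esper[|\zeta(\frac12+\I\tau)|^{s}]\sim\Psi(s,0)\,N^{s^2/4}$. For $s\ne0$, it is known only when $s=2$ or $s=4$. Gonek, Hughes and Keating \cite{GHK07} explained the product form of $\Psi$ by a \emph{splitting conjecture}, according to which the primes and the zeros contribute independently. In the language of \cite{JKN11,KN12}, $Y(\tau)$ should converge in the mod-Gaussian sense with parameters $L/2$ and residue $\Psi$.

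For matrices, \eqref{eq:KS} yields equivalents of the tail probabilities at the scale of the variance \cite{FMN16}. M\'eliot and Nikeghbali \cite{MN22} extended these equivalents to all deviations of size $o(m)$, with the analogy with $\zeta$ as one of their motivations. Their paper is our starting point. For $\zeta$ itself, Radziwi\l\l\ \cite{Rad11} conjectured that $\proba[X(\tau)\ge x]$ is equivalent to the Gaussian tail when $x=o(L)$, and to $\Psi(2k,0)$ times this tail when $x\sim kL$. The first statement was proved recently \cite{Asy26}. For the second, only the order of magnitude is known \cite{AB23,AB25,ABR26}, partly under the Riemann hypothesis.

Three other open problems concern the values at a bounded scale.
\begin{itemize}
\item Delbaen, Kowalski and Nikeghbali \cite{DKN15} conjectured the local limit theorem $\proba[Y(\tau)\in B]\sim\mathrm{area}(B)/(\pi L)$.
\item Ramachandra conjectured that $\{\zeta(\frac12+\I t),\,t\in\R\}$ is dense in $\C$. Kowalski and Nikeghbali \cite{KN12} deduced this from a uniform version of the Keating--Snaith conjecture with imaginary exponents.
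\item Selberg \cite{Sel92} conjectured that, for $a\neq0$, three quarters of the solutions of $\zeta(s)=a$ lie to the left of the critical line and one quarter to the right. See Lester \cite{Les15} for the solutions on the line.
\end{itemize}

\subsection{Connection with the statistics of the zeros}\label{sub:zeros}
List the rescaled ordinates $x_j=(\gamma_j-\tau)/d$ in non-decreasing order, with $j\in\Z$ and $x_0\le0<x_1$. List in the same way the real numbers $x_j^*$ such that $\E^{2\I\pi x_j^*/n}$ is an eigenvalue of $U_n$. The conjectures of Montgomery \cite{Mon73} and Rudnick--Sarnak \cite{RS96} state that, for continuous compactly supported $f$,
\begin{equation}
\esper\sum_{j_1,\dots,j_r\text{ distinct}}f(x_{j_1},\dots,x_{j_r})\longrightarrow\int_{\R^r}f(u)\,\det\left(\frac{\sin\pi(u_i-u_j)}{\pi(u_i-u_j)}\right)_{i,j\le r}\dd u.\label{eq:corr}
\end{equation}
We use three hypotheses. They involve only the ordinates, and none of them includes the Riemann hypothesis.
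\begin{enumerate}[leftmargin=2.2cm]
\item[(PC)] The convergence \eqref{eq:corr} holds for $r=2$.
\item[(GUE)] The convergence \eqref{eq:corr} holds for every $r$. In particular, $(x_j)$ converges in law to the sine process.
\item[(GUE$_c$)] One can couple $\tau$ and $U_n$ so that, with probability $1-O(N^{-c})$, we have $|x_j-x_j^*|\le N^{-c}$ for all $|j|\le N^c$.
\end{enumerate}
The first two are the usual pair correlation conjecture and GUE hypothesis. The third adds a rate to the convergence in law. The exponent $c\in(0,1)$ may be as small as one wishes. For comparison, the expected rate for a fixed statistic of the unfolded zeros is $N^{-2}$ \cite{BBLM06}.

Under the Riemann hypothesis, (GUE) determines the limit law of the \emph{ratios} $Z(\tau+hd)/Z(\tau)$; see \cite{CNN17,Sod18}. Correlation conjectures also give the constant term in the variance of $S(\tau)$ \cite{Gol87}, and, together with a further conjecture involving the primes, the third moments \cite{FG24}. The difficulty in going further is that a large part of $Y(\tau)$ is invisible in the window covered by the hypotheses. Nothing says \emph{a priori} that this part is independent of the nearby zeros.

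\subsection{A general method in order to pass from the zeros to the values}\label{sub:method}
Let $y(h)=Y(\tau+hd)-Y(\tau)$ be the process of increments. The law of $\tau$ is almost invariant by translation, so for $1\le H\le N$,
\begin{equation}
\esper\big[\E^{\I\kk{Y(\tau)}}\big]=\esper\left[\E^{\I\kk{Y(\tau)}}\,\frac1H\int_0^H\E^{\I\kk{y(h)}}\dd h\right]+O\Big(\frac1T\Big).\label{eq:average}
\end{equation}
The first factor on the right has modulus one, and the second depends essentially on the nearby zeros. No independence is needed to exploit this.
\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=2.2cm]
\item Use the hypothesis on the zeros to replace $y$ by its analogue for unitary matrices.
\item For matrices, prove a law of large numbers. The average in \eqref{eq:average} is small if $\kappa$ is not small. Otherwise it is close to a constant times the same average for a \emph{smoothed} field.
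\item Return to $\zeta$. The smoothed field is a short sum over the primes, whose law is known unconditionally.
\end{enumerate}
Step 2 produces $\Psi_U$, and Step 3 produces $\Psi_A$. The $\mathrm L^2$ computation of Step 2 is of the kind used for multiplicative chaos by Webb \cite{Web15}. It relies on a theorem of Claeys and Krasovsky \cite{CK15} and on a loop equation in the manner of Johansson \cite{Joh98} and Bourgade--Falconet \cite{BF22}.

\subsection{Main results and outline of the paper}\label{sub:results}
Set $m=\lfloor\sqrt N\rfloor$, define $Q$ by $m\,\E^{\gamma_E}\log Q=N$, and let
$$W_T=\chi_Q+\log\det(I-U_m),$$
the two terms being independent.

\begin{main}[Splitting of the law of $\log\zeta$]\label{thm:split}
Assume \emph{(GUE$_c$)} for some $c>0$. There exists $c_1>0$, depending only on $c$, such that
$$\sup_{B}\big|\proba[Y(\tau)\in B]-\proba[W_T\in B]\big|\lesssim(\log T)^{-c_1},$$
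where $B$ runs over the rectangles, bounded or not, with sides parallel to the axes.
\end{main}

The error is much smaller than any power of $1/\log\log T$. It therefore gives access to rare events.

\begin{main}[Sharp deviations, moments and local limit theorem]\label{thm:sharp}
Assume \emph{(GUE$_c$)} for some $c>0$. There exists $\varepsilon>0$, depending only on $c$, with the following properties.
\begin{enumerate}
\item Let $e$ be one of the vectors $(\pm1,0)$, $(0,\pm1)$. If $x/\sqrt L\to+\infty$ and $x\le\varepsilon L$, then
$$\proba[\langle e,Y(\tau)\rangle\ge x]=\frac{\E^{-x^2/L}}{2x}\sqrt{\frac L\pi}\;\Psi\Big(\frac{2x}L\,e\Big)\,(1+o(1)).$$
\item Uniformly for $s\in\C$ with $|s|\le\varepsilon$ and $\Re s\ge0$,
$$\frac1T\int_T^{2T}|\zeta(\tfrac12+\I t)|^s\dd t=\Psi(s,0)\,(\log T)^{s^2/4}\,\big(1+O((\log T)^{-\varepsilon})\big).$$
\item For every bounded Borel set $B\subset\C$ with negligible boundary, $\pi L\,\proba[Y(\tau)\in B]\to\mathrm{area}(B)$.
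\end{enumerate}
\end{main}

The two remaining theorems require no rate of convergence.

\begin{main}[Pair correlation implies Ramachandra's conjecture]\label{thm:dense}
Assume \emph{(PC)}. Then $\{\zeta(\frac12+\I t),\,t\in\R\}$ is dense in $\C$. More precisely, for every continuous compactly supported $g$ on $\C$,
$$\frac1M\int_T^{2T}g\big(\zeta(\tfrac12+\I t)\big)\,|\zeta'(\tfrac12+\I t)|\dd t\longrightarrow\frac1{2\pi}\iint_{\R^2}\frac{g(u+\I v)}{|u+\I v|}\dd u\dd v.$$
\end{main}

\begin{main}[The GUE hypothesis implies Selberg's conjecture]\label{thm:apoints}
Assume \emph{(GUE)}.
\begin{enumerate}
\item Fix $a\ne0$. Among the solutions of $\zeta(s)=a$ with $T<\Im s\le2T$, a proportion $\frac34+o(1)$ have $\Re s<\frac12$, and a proportion $\frac14+o(1)$ have $\Re s>\frac12$.
\item We have $\proba[Z(\tau)>0]\to\frac12$, and $X(\tau)$ becomes uniformly distributed modulo every positive real number.
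\end{enumerate}
\end{main}

The last item settles, under (GUE), the problem on the sign of $Z$ studied by Gonek and Ivi\'c \cite{GI17}. It also gives Benford's law on the critical line; Kontorovich and Miller \cite{KM05} proved this law slightly to the right of the line.

All four theorems are conditional, and we make no progress on the hypotheses themselves. Theorem \ref{thm:sharp} covers only small exponents and the beginning of the range of large deviations. The moment of order $s$ comes from an event of probability about $N^{-s^2/4}$, and (GUE$_c$) says nothing about events of probability less than $N^{-c}$.
\medskip

\noindent\textbf{Outline of the paper.} Section \ref{sec:increments} expresses the increments in terms of the nearby zeros. Section \ref{sec:averages} contains the estimates on random matrices. Theorems \ref{thm:split} and \ref{thm:sharp} are proved in Section \ref{sec:split}, and Theorems \ref{thm:dense} and \ref{thm:apoints} in Section \ref{sec:curve}.

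\section{Estimation of the increments}\label{sec:increments}

We use four unconditional results that go back to Selberg \cite{Sel46}. See \cite{Tsa84} for (S1), \cite{Fuj74} and \cite[Theorem 4]{Tsa86} for (S2) with $|v|<1$, and \cite{Tsa86} for this form of (S4).
\begin{enumerate}[label=(S\arabic*)]
\item The variable $X(\tau)/\sqrt{L/2}$ converges in law to a standard Gaussian.
\item For $|v|\le T/2$, we have $\esper[|S(\tau+v)-S(\tau)|^2]\lesssim\log(2+|v|N)$.
\item For $u\ge0$, the number of zeros with $b\ge u$ and $|\gamma|\le T$ is $O(T^{1-u/4}\log T)$.
\item If $K$ is entire and $K^*(u)=\sup_{|v|\le2}|K(\pm u+\I v)|=O(u^{-2})$, then for $t\ge1$,
\begin{align*}
\int_\R Y(t+u)K(u)\dd u&=\sum_{l\ge2}\frac{\Lambda(l)}{l^{1/2+\I t}\log l}\int_\R K(u)\,l^{-\I u}\dd u\\
&\quad+2\pi\sum_{b>0}\int_0^bK(\gamma-t-\I v)\dd v+O(K^*(t)).
\end{align*}
\end{enumerate}
By (S2), the number of points $x_j$ in a fixed interval is bounded in $\mathrm L^2$.

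\subsection{A local product formula}
Set $\nu(h)=\mathcal N(\tau+hd)-\mathcal N(\tau)$. Let $\Omega_R$ be the event that all the zeros with $|x_j|\le R$ are on the critical line. A zero off the line has the same ordinate as its mirror image, so $\Omega_R$ holds as soon as the points $x_j\in[-R,R]$ are distinct. This remark is also the basis of \cite{GLSS25}.

\begin{lemma}\label{lem:product}
Let $1\le H\le R/2\le N$. For $|h|\le H$, we have
$$y(h)=\sum_{|x_j|\le R}\log\Big|1-\frac h{x_j}\Big|+\I\pi(\nu(h)-h)+\mathcal E(h),\qquad\esper\Big[\one_{\Omega_R}\sup_{|h|\le H}|\mathcal E(h)|\Big]\lesssim\frac{H^2\sqrt{\log R}}R.$$
\end{lemma}

\begin{proof}
The imaginary part is given by \eqref{eq:theta}. For the real part, let $|t-\tau|\le Hd$. Hadamard's factorisation and Stirling's formula give
$$\frac{Z'(t)}{Z(t)}=\sum_\rho\frac{t-\gamma}{(t-\gamma)^2+b^2}+O(1),$$
the zeros being ordered by $|\gamma-\tau|$. Set $r=Rd$. On $\Omega_R$, the zeros with $|\gamma-\tau|\le r$ give the logarithmic derivative of $\prod_{|x_j|\le R}(t-\gamma_j)$. For the other zeros, the summand is
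$$\frac1{\tau-\gamma}+O\Big(\frac{|b|+Hd}{(\tau-\gamma)^2}\Big).$$
We have $\esper[\one_{|\gamma-\tau|>r}\,(\tau-\gamma)^{-2}]\le2/(Tr)$, and $\sum_{|\gamma|\le4T}(|b|+Hd)\lesssim HT$ by (S3). Hence the remainders have total expectation $O(H/r)$, those with $|\gamma|>4T$ contributing $O(N/T)$.

Extend $\mathcal N$ to an odd function and set $\Delta(v)=\mathcal N(\tau+v)+\mathcal N(\tau-v)-2\mathcal N(\tau)$. An integration by parts gives
$$\sum_{|\gamma-\tau|>r}\frac1{\gamma-\tau}=-\frac{\Delta(r)}r+\int_r^\infty\frac{\Delta(v)}{v^2}\dd v.$$
For $v\le T/2$, (S2) gives $\esper|\Delta(v)|\lesssim v^2/T+\sqrt{\log(2+vN)}$. For $v>T/2$, the Riemann--von Mangoldt formula gives $|\Delta(v)|\lesssim T\log(2+v/T)$. So the sum is $O(\sqrt{\log R}/r)$ in $\mathrm L^1$. It remains to integrate over an interval of length at most $Hd$.
\end{proof}

\subsection{Comparison with unitary matrices}
The matrix analogues of $Y$ and $y$ are
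$$Y^*(h)=\log\det(I-\E^{-2\I\pi h/n}U_n)=-\sum_{j\ge1}\frac{\operatorname{tr}(U_n^j)}j\,\E^{-2\I\pi jh/n}\quad;\quad y^*(h)=Y^*(h)-Y^*(0).$$
The points $x_j^*\in(-\frac n2,\frac n2]$ form a determinantal process with the projection kernel $\frac{\sin\pi(x-x')}{n\sin(\pi(x-x')/n)}$. In particular, $\sum f(x_j^*)$ has mean $\int f$ and variance at most $\int f^2$.

From now until the end of Section \ref{sec:split}, we fix $c\in(0,1)$, we allow the constants to depend on $c$, and we set
$$H=n^{c/100}.$$

\begin{lemma}\label{lem:coupling}
Assume \emph{(GUE$_c$)}. Then
$$\esper\left[\min\left(1,\int_{-2H}^{2H}|y(h)-y^*(h)|\dd h\right)\right]\lesssim H^{-3}.$$
Moreover, at most $O(MH^{-7})$ zeros with $\gamma\in[T,2T]$ are off the critical line.
\end{lemma}

\begin{proof}
Let $R=H^{10}$. We have $\Re y^*(h)=\sum\log\big|\frac{\sin(\pi(x_j^*-h)/n)}{\sin(\pi x_j^*/n)}\big|$, the sum running over one period. For $|h|\le2H$, the term indexed by $x=x_j^*$ equals
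$$\log\Big|1-\frac hx\Big|+O\Big(\frac{R^2}{n^2}\Big)\ \text{ if }|x|\le R,\qquad-\frac{\pi h}n\cot\frac{\pi x}n+O\Big(\frac{H^2}{x^2}\Big)\ \text{ if }R<|x|\le\frac n2.$$
The sum of the cotangent terms is centered, with variance $O(H^2/R)$. Also, $\Im y^*$ has slope $-\pi$ and jumps by $\pi$ at each $x_j^*$. So $y^*$ satisfies the formula of Lemma \ref{lem:product} with the points $x_j^*$, and with an error whose supremum is $O(H^{-4})$ in $\mathrm L^1$.

The two-point function of $(x_j^*)$ is at most $1$. Hence, outside an event of probability $O(RN^{-c/4})=O(H^{-15})$, all of the following hold:
\begin{itemize}
\item the matching in (GUE$_c$) takes place;
\item at most $\frac12N^{c/4}$ points $x_j^*$ lie in $[-2R,2R]$, and they are more than $2N^{-c}$ apart;
\item no point $x_j^*$ is within $N^{-c/2}$ of $0$ or $\pm R$.
\end{itemize}
Then $|x_j|\le R$ if and only if $|x_j^*|\le R$, and $\Omega_R$ holds. Replacing one $x_j$ by $x_j^*$ changes the main term of Lemma \ref{lem:product} by $O(HN^{-c/2}+N^{-c}\log N)$ in $\mathrm L^1([-2H,2H])$. The total change is $O(HN^{-c/4})$, which proves the first claim. The second follows from $\proba[\Omega_R^{\mathrm c}]\lesssim H^{-15}$ and the Cauchy--Schwarz inequality, applied to the number of zeros off the line with $|x_j|\le1$.
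\end{proof}

\section{Local averages and their speed of convergence}\label{sec:averages}

\subsection{Control of the Fourier transforms}
The next inequality is a relative of the bounds on Toeplitz determinants with unimodular symbols used in \cite{Joh97}.

\begin{lemma}\label{lem:determinant}
Consider a determinantal process whose kernel $K$ is an orthogonal projection. If $|f|=1$ everywhere and $f=1$ outside a compact set, then
$$\Big|\esper\prod_jf(x_j)\Big|\le\exp\left(-\frac14\iint|f(x)-f(x')|^2\,|K(x,x')|^2\dd x\dd x'\right).$$
\end{lemma}

\begin{proof}
The expectation is the Fredholm determinant of the operator $A=KfK$ on the range of $K$. With $B=(1-K)fK$ we have $A^*A=1-B^*B$, so $|\det A|^2\le\exp(-\operatorname{tr}B^*B)$. Since $B=(1-K)(f-1)K$ and $\int|K(x,x')|^2\dd x'=K(x,x)$, the trace equals one half of the double integral.
\end{proof}

For $\kappa=(\alpha,\beta)$, set $\|\kappa\|^2=\min(1,\alpha^2+\mathrm{dist}(\beta,2\Z)^2)$.

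\begin{proposition}[Decay of correlations]\label{prop:decay}
There are absolute constants $c_0,h_0>0$ such that the following holds for $h\ge h_0$ and $|\alpha|\le h^{1/10}$.
\begin{enumerate}
\item If $h\le n/4$, then $|\esper[\E^{\I\kk{y^*(h)}}]|\le h^{-c_0\|\kappa\|^2}$.
\item Under \emph{(GUE)}, $\limsup_{T\to\infty}|\esper[\E^{\I\kk{y(h)}}]|\le h^{-c_0\|\kappa\|^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first item, we apply Lemma \ref{lem:determinant} to
$$f(x)=\left|\frac{\sin(\pi(x-h)/n)}{\sin(\pi x/n)}\right|^{\I\alpha}\E^{\I\pi\beta\one_{0<x\le h}}.$$
For the second, we apply it to the sine process, with $f(x)=|1-h/x|^{\I\alpha}\,\E^{\I\pi\beta\one_{0<x\le h}}$ on $[-R,R]$ and $f=1$ elsewhere. This suffices by Lemma \ref{lem:product}, letting $T$ and then $R$ go to infinity. Indeed $\proba[\Omega_R]\to1$, and $\prod f(x_j)$ is a bounded and almost surely continuous functional of the configuration.

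In both cases $|K(x,x')|\ge\frac{|\sin\pi(x-x')|}{\pi|x-x'|}$. For $|x|\le\sqrt h$, the function $f$ equals, up to a constant phase,
$$f_0(x)+O(|\alpha|h^{-1/2}),\qquad f_0(x)=|x|^{-\I\alpha}\,\E^{\I\pi\beta\one_{x>0}}.$$
The function $q(x,x')=|f_0(x)-f_0(x')|^2$ is invariant by dilations. On $\mathcal B=\{1\le|x|,|x'|\le2\}$, we have $q\lesssim\|\kappa\|^2$ and $|\nabla q|\lesssim(1+|\alpha|)\|\kappa\|^2$. Moreover $\iint_{\mathcal B}q\gtrsim\|\kappa\|^2$. Indeed, the pairs of the same sign contribute $\gtrsim\min(1,\alpha^2)$, while $\mathrm{dist}(\beta,2\Z)^2\lesssim q+\alpha^2$ for pairs of opposite signs.

Let $h^{1/4}\le s\le\frac12h^{1/2}$. Then
$$\iint_{s\mathcal B}|f(x)-f(x')|^2|K|^2\ge\frac1{16\pi^2}\iint_{\mathcal B}q(x,x')\sin^2(\pi s(x-x'))\dd x\dd x'-O\big(|\alpha|\,\|\kappa\|\,h^{-1/2}\big).$$
An integration by parts replaces $\sin^2$ by $\frac12$, with an error $O((1+|\alpha|)\|\kappa\|^2/s)$. So the left-hand side is $\gtrsim\|\kappa\|^2$. We conclude by summing over the dyadic values of $s$, whose number is $\gtrsim\log h$.
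\end{proof}

\subsection{Small frequencies}
Set $\mu(\kappa)=\esper[\E^{\I\kk{Y^*(0)}}]$, which is estimated by \eqref{eq:KS}. We fix $\kappa_1>0$ small enough, with in particular $\kappa_1^2\le c/800$.

We need the Fisher--Hartwig formula for two close singularities, due to Claeys and Krasovsky \cite[Theorem 1.11]{CK15}. We use only the following case. For each fixed $z$ in a neighborhood of $0$ in $\C^2$ and each $\eta>0$, uniformly for $n^\eta\le h\le\sqrt n$,
\begin{equation}
\esper\big[\E^{\langle z,y^*(h)\rangle}\big]=\Psi_U(z)\Psi_U(-z)\,\big(n\,|1-\E^{2\I\pi h/n}|\big)^{\frac{z\cdot z}2}\,\big(1+O_z(n^{-\eta/2})\big).\label{eq:CK}
\end{equation}
Uniformity in $z$ is automatic, up to an arbitrarily small power of $n$. Indeed, along any sequence $h=h_n$, the relative error $e_n(z)$ is holomorphic, and it is at most $n^{O(1)}$ by \eqref{eq:KS} and the Cauchy--Schwarz inequality. So Hartogs' lemma applies to $\log|e_n|/\log n$. Consequently, uniformly for $|\kappa|\le\kappa_1$ and $H^{3/4}\le h\le H$,
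\begin{equation}
\esper\big[\E^{\I\kk{y^*(h)}}\big]=\varrho_\kappa(h)+O(H^{-1/4}),\qquad\varrho_\kappa(h)=|\mu(\kappa)|^2\exp\Bigg(\frac{|\kappa|^2}2\sum_{j\ge1}\frac{\cos(2\pi jh/n)}j\Bigg).\label{eq:twopoint}
\end{equation}
On this range, $\varrho_\kappa$ is bounded and monotone.

Let $\vartheta_1,\dots,\vartheta_n$ be the eigenangles of $U_n$. We have $\kk{Y^*(0)}=\sum_lu(\vartheta_l)$, where
$$u(\vartheta)=\alpha\log|1-\E^{\I\vartheta}|+\tfrac\beta2(\vartheta-\pi)\qquad(0<\vartheta<2\pi).$$
The Fourier coefficients of $u$ satisfy $|u_j|=|\kappa|/(2|j|)$. We write $[u,v]=\sum_j|j|\,u_jv_{-j}$. From now until the end of Section \ref{sec:split}, we set $R=\sqrt H$.

\begin{lemma}\label{lem:loop}
Let $|\kappa|\le\kappa_1$ and $J=n/R$. Let $v(\vartheta)=\sum_{0<|j|\le J}v_j\E^{\I j\vartheta}$ be real, with $|v_j|\le\kappa_1/|j|$, and let $V=\sum_lv(\vartheta_l)$. Then
$$\esper\big[\E^{\I\kk{Y^*(0)}+\I V}\big]=\mu(\kappa)\,\E^{-[u,v]-\frac12[v,v]}+O(H^{-1/4}).$$
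\end{lemma}

\begin{proof}
For $s\in[0,1]$, set $F_s=\E^{\I\kk{Y^*(0)}+\I sV}$. Let
$$\psi(\vartheta)=-\I\sum_j\mathrm{sgn}(j)\,v_j\,(\E^{\I j\vartheta}-1)\qquad;\qquad w=\psi\,(u'+sv').$$
Since $\psi(0)=0$ and $u'=\frac\alpha2\cot\frac\vartheta2+\frac\beta2$, the function $w$ is a trigonometric polynomial of degree at most $2J$. We integrate $\sum_l\partial_{\vartheta_l}\big(\psi(\vartheta_l)F_s\prod_{i<i'}|\E^{\I\vartheta_i}-\E^{\I\vartheta_{i'}}|^2\big)$ over $(0,2\pi)^n$. There is no boundary term, so
$$\esper\Bigg[F_s\Bigg(\frac12\sum_{l,l'}(\psi(\vartheta_l)-\psi(\vartheta_{l'}))\cot\frac{\vartheta_l-\vartheta_{l'}}2+\I\sum_lw(\vartheta_l)\Bigg)\Bigg]=0,$$
the diagonal terms being defined by continuity. Put $p_j=\operatorname{tr}(U_n^j)$. For the function $\E^{\I j\vartheta}$ with $j>0$, the half double sum equals $\I(np_j+\sum_{0<i<j}p_ip_{j-i})$. For $\psi$, it is therefore equal to
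$$nV+2\Re\sum_{i,i'\ge1}v_{i+i'}\,p_ip_{i'}.$$
The mixed moments of the $p_j$ of weighted degree at most $n$ are those of independent complex Gaussians of variances $j$ \cite{DE01}. Hence the last sum has squared $\mathrm L^2$ norm $2\sum ii'|v_{i+i'}|^2\lesssim J^2$.

Next, $|\psi(\vartheta)|\lesssim\min(J|\vartheta|,\log n)$ on $[-\pi,\pi]$ and $\|v'\|_2^2\lesssim J$, so $\|w\|_2^2\lesssim J\log^2n$. The variance of $\sum_lw(\vartheta_l)$ is at most $\sum|j||w_j|^2\lesssim J^2\log^2n$. Its mean is $nw_0$, and $w_0=-[u,v]-s[v,v]$ by an integration by parts. We obtain
$$\frac{\mathrm d}{\mathrm ds}\esper[F_s]=\I\,\esper[F_sV]=-([u,v]+s[v,v])\,\esper[F_s]+O\Big(\frac{\log n}R\Big).$$
Since $[v,v]\ge0$ and $\E^{|[u,v]|}\lesssim n^{\kappa_1^2}\le R^{1/4}$, solving this equation gives the result, with an error $O(R^{-3/4}\log n)$.
\end{proof}

Fix an even Schwartz function $k$ whose transform $\widehat k(\xi)=\int k(x)\E^{-2\I\pi\xi x}\dd x$ takes its values in $[0,1]$, equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. For a function $f$ of the variable $h$, we set $\widetilde f(h)=\int f(h+Rx)k(x)\dd x$. We also define
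$$\sigma^2=\sum_{j\ge1}\frac{\widehat k(Rj/n)^2}j\quad;\quad\Gamma=\mu(\kappa)\,\E^{|\kappa|^2\sigma^2/4}\quad;\quad D(f)=\frac1H\int_0^H\Big(\E^{\I\kk{f(h)}}-\Gamma\,\E^{\I\kk{\widetilde f(h)}}\Big)\dd h.$$
By \eqref{eq:KS}, $\Gamma=O(1)$ for $|\kappa|\le\kappa_1$. Adding a constant to $f$ does not change $|D(f)|$.

\begin{proposition}[Law of large numbers]\label{prop:lln}
For $|\kappa|\le\kappa_1$, we have $\esper[|D(y^*)|^2]\lesssim H^{-1/4}$.
\end{proposition}

\begin{proof}
We may replace $y^*$ by $Y^*$. Let $A_0(h)=\E^{\I\kk{Y^*(h)}}$ and $A_1(h)=\Gamma\,\E^{\I\kk{\widetilde Y^*(h)}}$. The smoothing multiplies the $j$-th term of the series for $Y^*$ by $\widehat k(Rj/n)$. For $i,i'\in\{0,1\}$ and $H^{3/4}\le|h|\le H$, we claim that
$$\esper\big[A_i(h)\overline{A_{i'}(0)}\big]=|\mu(\kappa)|^2\exp\Bigg(\frac{|\kappa|^2}2\sum_{j\ge1}\widehat k(Rj/n)^{i+i'}\,\frac{\cos(2\pi jh/n)}j\Bigg)+O(H^{-1/4}),$$
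with the convention $0^0=1$. For $i+i'=0$, this is \eqref{eq:twopoint}. For $i+i'=1$, it follows from the invariance by rotation and Lemma \ref{lem:loop} with $V=-\kk{\widetilde Y^*(\pm h)}$. For $i+i'=2$, it is Lemma \ref{lem:loop} with $u=0$ and $V=\kk{\widetilde Y^*(h)-\widetilde Y^*(0)}$.

By partial summation, removing the factor $\widehat k^{\,i+i'}$ changes the series by $O(R/|h|)=O(H^{-1/4})$. So the four correlations all equal $\varrho_\kappa(|h|)+O(H^{-1/4})$, and they cancel when $|D(Y^*)|^2$ is expanded. The pairs $(h,h')$ with $|h-h'|<H^{3/4}$ contribute $O(H^{-1/4})$.
\end{proof}

\section{Proof of the splitting theorem and of the sharp deviations}\label{sec:split}

Throughout this section we assume (GUE$_c$).

\subsection{The characteristic function}
Let $Y_R(t)=\int Y(t+Rxd)\,k(x)\dd x$, so that $Y_R(\tau+hd)=Y(\tau)+\widetilde y(h)$.

\begin{lemma}\label{lem:primes}
For $|\kappa|\le\kappa_1$, we have $\esper[\E^{\I\kk{Y_R(\tau)}}]=\Psi_A(\I\kappa)\,\E^{-|\kappa|^2\sigma^2/4}+O(H^{-1})$.
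\end{lemma}

\begin{proof}
Let $q=T^{1/R}$. We apply (S4) to $K(u)=\frac1{Rd}k(\frac u{Rd})$, which satisfies $|K(u+\I v)|\lesssim\frac{q^{|v|}}{Rd}(1+\frac{|u|}{Rd})^{-2}$. The sum over the prime powers is
$$P(t)=\sum_{2\le l\le q}\frac{\Lambda(l)}{l^{1/2+\I t}\log l}\,\widehat k\Big(\frac{\log l}{\log q}\Big),$$
and
$$\esper|Y_R(\tau)-P(\tau)|\lesssim\frac1T\sum_{b>0,\ \gamma\in[T,2T]}b\,q^b+T^{-1/4}.$$
By (S3), $\sum b^2q^{2b}\lesssim T/N$ over the same zeros. By Lemma \ref{lem:coupling}, there are $O(TNH^{-7})$ of them. The Cauchy--Schwarz inequality gives $\esper|Y_R(\tau)-P(\tau)|\lesssim H^{-3}$.

Let $P^C$ be obtained from $P(\tau)$ by replacing each $p^{-\I\tau}$ by $C_p$, and let $r=2\lceil L^2\rceil$. We have $q^r=T^{o(1)}$, and $|\esper[(l/l')^{\I\tau}]|\lesssim\max(l,l')/T$ for distinct positive integers $l,l'$. So the moments of $\kk{P(\tau)}$ and $\kk{P^C}$ of order at most $r$ agree up to $O(T^{-1/2})$. Moreover,
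$$\frac{\esper[\kk{P^C}^r]}{r!}\le2^{-r}\,\esper\big[\E^{2|\kk{P^C}|}\big]\le2^{-r}\E^{O(L)}.$$
By Taylor's formula, the characteristic functions of $P(\tau)$ and $P^C$ at $\kappa$ differ by $O(1/N)$.

Up to an error $O(q^{-1/8})$ in $\mathrm L^2$, the variable $P^C$ equals $\chi_{\sqrt q}+\sum_{\sqrt q<p\le q}\widehat k(\frac{\log p}{\log q})\,C_p/\sqrt p$. By \eqref{eq:Euler} and Mertens' theorem, its characteristic function is $\Psi_A(\I\kappa)\,\E^{-|\kappa|^2\sigma_0^2/4}+O(R/N)$, with
$$\sigma_0^2=\gamma_E+\log\frac N{2R}+\int_{1/2}^1\frac{\widehat k(\xi)^2}\xi\dd\xi.$$
Finally, splitting the sum that defines $\sigma^2$ at $j=n/(2R)$ shows that $\sigma^2=\sigma_0^2+O(R/N)$.
\end{proof}

\begin{proposition}\label{prop:cf}
There exists $c_2>0$ such that, uniformly for $|\kappa|\le H^{1/20}$,
$$\esper\big[\E^{\I\kk{Y(\tau)}}\big]=\esper\big[\E^{\I\kk{W_T}}\big]+O(N^{-c_2}).$$
\end{proposition}

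\begin{proof}
We begin with the model. By \eqref{eq:KS} and \eqref{eq:Euler}, locally uniformly for $\Re z_1>-1$,
\begin{equation}
\esper\big[\E^{\langle z,W_T\rangle}\big]=N^{\frac{z\cdot z}4}\big(\Psi(z)+O(N^{-1/2})\big).\label{eq:model}
\end{equation}
If $|\kappa|\le N$, each prime $p\in(N^8,Q]$ contributes to the characteristic function a factor of modulus at most $1-|\kappa|^2/(5p)$. The sum of $1/p$ over these primes is $(\frac12+o(1))L$, so
\begin{equation}
\big|\esper\big[\E^{\I\kk{W_T}}\big]\big|\le\E^{-|\kappa|^2L/11}\qquad(|\kappa|\le N).\label{eq:modeldecay}
\end{equation}

\emph{First case: $|\kappa|\le\kappa_1$.} As in \eqref{eq:average},
$$\esper\big[\E^{\I\kk{Y(\tau)}}\big]-\Gamma\,\esper\big[\E^{\I\kk{Y_R(\tau)}}\big]=\esper\big[\E^{\I\kk{Y(\tau)}}D(y)\big]+O(1/T).$$
In the integrals defining $\widetilde y$ and $\widetilde y^*$, the range $|x|>R$ contributes $O(1/H)$ in $\mathrm L^1$. This follows from the rapid decay of $k$ and the crude bounds $\esper|y(h)|\lesssim\log(T+|h|)$ and $\esper|y^*(h)|\lesssim n$. The range $|x|\le R$ involves only the values of $y$ and $y^*$ on $[-2H,2H]$. Since $D$ is bounded, Lemma \ref{lem:coupling} gives $\esper|D(y)-D(y^*)|\lesssim1/H$. By Proposition \ref{prop:lln}, $\esper|D(y)|\lesssim H^{-1/8}$. With Lemma \ref{lem:primes} and the definition of $\Gamma$, we get
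$$\esper\big[\E^{\I\kk{Y(\tau)}}\big]=\Psi_A(\I\kappa)\,\mu(\kappa)+O(H^{-1/8})=\Psi(\I\kappa)\,N^{-|\kappa|^2/4}+O(H^{-1/8}).$$
This agrees with \eqref{eq:model}.

\emph{Second case: $\kappa_1<|\kappa|\le H^{1/20}$.} By \eqref{eq:modeldecay}, it suffices to bound the characteristic function of $Y(\tau)$. By \eqref{eq:average} and Lemma \ref{lem:coupling}, its modulus is at most $\sqrt{\mathcal I}+O(1/H)$, where
$$\mathcal I=\esper\left[\left|\frac1H\int_0^H\E^{\I\kk{y^*(h)}}\dd h\right|^2\right]=\frac2H\,\Re\int_{H^{3/4}}^H\Big(1-\frac hH\Big)\esper\big[\E^{\I\kk{y^*(h)}}\big]\dd h+O(H^{-1/4}).$$
If $\|\kappa\|\ge\kappa_1$, Proposition \ref{prop:decay} gives $\mathcal I\lesssim H^{-3c_0\kappa_1^2/4}+H^{-1/4}$. Otherwise $\kappa=\kappa'+(0,2l)$, with $|\kappa'|<\kappa_1$ and $l$ a non-zero integer. Since $\Im y^*(h)+\pi h\in\pi\Z$, Equation \eqref{eq:twopoint} shows that the expectation under the integral is $\E^{-2\I\pi lh}\varrho_{\kappa'}(h)+O(H^{-1/4})$. As $\varrho_{\kappa'}$ is bounded and monotone, an integration by parts gives $\mathcal I\lesssim H^{-1/4}$.
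\end{proof}

\subsection{Probabilities and moments}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $A=N^{c_1}$, with $c_1$ so small that $A^2\le H^{1/20}$ and $A^7\le N^{c_2}$. By \eqref{eq:modeldecay} and Esseen's concentration inequality, each coordinate of $W_T$ falls in a given interval of length $1/A$ with probability $O(1/A)$.

Let $\xi$ be an independent variable with a Schwartz density on $\C$ whose Fourier transform is supported in the unit disc. For a rectangle $B$ of area $O(A^2)$, Fourier inversion and Proposition \ref{prop:cf} give
$$\big|\proba[Y(\tau)+A^{-2}\xi\in B]-\proba[W_T+A^{-2}\xi\in B]\big|\lesssim A^2\cdot A^4\cdot N^{-c_2}\le1/A.$$
We have $\proba[|A^{-2}\xi|>1/A]\lesssim1/A$. Enlarging and shrinking $B$ by $1/A$, we obtain the theorem for the rectangles contained in $[-A,A]^2$. This square contains $W_T$ with probability $1-O(L/A^2)$. It therefore contains $Y(\tau)$ with probability $1-O(1/A)$, and the general case follows.
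\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) By \eqref{eq:model}, $\langle e,W_T\rangle$ converges in the mod-Gaussian sense on the strip $|\Re s|<1$, with parameters $L/2$ and residue $\Psi(se)$. The stated equivalent therefore holds for $W_T$, by \cite[Theorem 4.2.1]{FMN16} in the form recalled in \cite[Section 1.3]{MN22}. Its main term is at least $N^{-\varepsilon^2-o(1)}$. If $\varepsilon^2<c_1$, the error in Theorem \ref{thm:split} is negligible.

(2) By an integration by parts and Theorem \ref{thm:split}, the expectations of the function $x\mapsto\E^{sx}\one_{|x|\le2L}$ at $X(\tau)$ and at $\Re W_T$ differ by $O(LN^{2\varepsilon-c_1})$. The range $x>2L$ contributes $O(N^{2\varepsilon-3})$ to both moments, because $\esper[\E^{2X(\tau)}]$ and $\esper[\E^{2\Re W_T}]$ are $O(N)$. On the range $x<-2L$, we have $|\E^{sx}|\le1$. This range has probability $O(N^{-1/2})$ for $\Re W_T$, by \eqref{eq:model} with $z=(-\frac12,0)$. By Theorem \ref{thm:split}, it has probability $O(N^{-c_1})$ for $X(\tau)$. We conclude with \eqref{eq:model}, since $|\Psi(s,0)N^{s^2/4}|\gtrsim N^{-\varepsilon^2/4}$.

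(3) If $g$ is integrable with a compactly supported Fourier transform, then \eqref{eq:model}, \eqref{eq:modeldecay} and dominated convergence give $\pi L\,\esper[g(W_T)]\to\int g$. The indicator of a bounded rectangle lies between two such functions with arbitrarily close integrals. So the claim holds for $W_T$ and rectangles. It passes to $Y(\tau)$ because $LN^{-c_1}\to0$. A general $B$ is approximated from inside and outside by finite unions of rectangles.
\end{proof}

\section{Proof of the theorems on the curve \texorpdfstring{$\zeta(\frac12+\I t)$}{zeta(1/2+it)}}\label{sec:curve}

In this section we assume (PC), and $H$ and $R$ are again free parameters. Where $|Z|$ is typically large, the curve crosses a given bounded region along almost straight lines through the origin, one for each zero. We shall see that the directions of these lines are equidistributed.

\subsection{High and low points}
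Let $w(t)=\one_{|Z(t)|>1}$ and $0<\delta<\frac1{10}$. We call a point $t$:
\begin{itemize}
\item \emph{low} if $|Z|\le\delta$ on $[t-d/\delta,t+d/\delta]$;
\item \emph{high} if $w(t)=1$, and $|Z|\ge1/\delta$ at each point of this interval whose distance to the ordinates is at least $\delta d$.
\end{itemize}

\begin{lemma}\label{lem:highlow}
If $\delta=\delta_T$ goes to $0$ slowly enough, then $\tau$ is high with probability $\frac12+o(1)$, and low with probability $\frac12+o(1)$.
\end{lemma}

\begin{proof}
It suffices to treat a fixed $\delta$. We apply Lemma \ref{lem:product} with $H=1/\delta$ and $R=2H$. By (PC), $\proba[\Omega_R]\to1$. The number of points $x_j\in[-R,R]$ and the variable $1/\min|x_j|$ are tight. Hence there is a tight family of variables $A\ge0$ such that $\Re y(h)\le A$ for $|h|\le H$, and $\Re y(h)\ge-A$ if in addition $h$ is at distance at least $\delta$ from all the $x_j$. By (S1), each of the two events $\pm X(\tau)>A+\log(1/\delta)$ has probability $\frac12+o(1)$.
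\end{proof}

We fix such a choice of $\delta$. The lemma implies that $\proba[w(\tau+hd)\ne w(\tau)]\to0$, uniformly for bounded $h$. Let $F$ be a function, depending on $T$, with $|F|\lesssim N$ on $[T,3T]$ and $\esper[|F(\tau)|^2]\lesssim1$. Translating $\tau$ as in \eqref{eq:average}, we get for each fixed $H$:
\begin{equation}
\big|\esper[F(\tau)]\big|+\big|\esper[w(\tau)F(\tau)]\big|\le2\,\esper\left|\frac1H\int_0^HF(\tau+hd)\dd h\right|+o(1).\label{eq:vdc}
\end{equation}

We call an ordinate \emph{isolated} if no other zero has its ordinate within $2\delta d$ of it. It then belongs to a simple zero on the critical line. By (PC), all but $o(M)$ ordinates in $[T,2T]$ are isolated. An isolated ordinate within $d$ of a high (respectively, low) point is called a \emph{high} (respectively, \emph{low}) \emph{ordinate}. It cannot be both, as one sees by evaluating $Z$ at $\gamma+\delta d$.

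The equidistribution of the $\theta(\gamma)$ modulo $\pi$ is a conjecture of Odlyzko; see \cite{AdR15}. We need it for the high ordinates as well.

\begin{proposition}\label{prop:directions}
All but $o(M)$ ordinates in $[T,2T]$ are high or low. For every continuous $\pi$-periodic function $f$, with sums over $\gamma\in[T,2T]$,
$$\frac1M\sum_\gamma f(\theta(\gamma))\to\frac1\pi\int_0^\pi f\qquad;\qquad\frac1M\sum_{\gamma\text{ high}}f(\theta(\gamma))\to\frac1{2\pi}\int_0^\pi f.$$
\end{proposition}

\begin{proof}
Let $\phi$ be a continuous probability density supported in $[-1,1]$. Set $w_\gamma=\int\phi(x)\,w(\gamma-xd)\dd x$. Define $e_\gamma$ in the same way, with $w$ replaced by the indicator of the points which are neither high nor low. By Lemma \ref{lem:highlow} and the Cauchy--Schwarz inequality, $\sum e_\gamma=o(M)$. An isolated ordinate which is neither high nor low has $e_\gamma=1$, whence the first claim. Every isolated ordinate satisfies $|w_\gamma-\one_{\gamma\text{ high}}|\le e_\gamma$. So, for $l\in\Z$,
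$$\frac1M\sum_{\gamma\text{ high}}\E^{2\I l\theta(\gamma)}=\esper\Big[w(\tau)\sum_j\phi(x_j)\,\E^{2\I l\theta(\gamma_j)}\Big]+o(1).$$
The same identity holds for all the ordinates, without the factor $w(\tau)$.

We apply \eqref{eq:vdc} to $F(t)=\sum_\gamma\phi(\frac{\gamma-t}d)\,\E^{2\I l\theta(\gamma)}-\one_{l=0}$. By \eqref{eq:theta}, the average on the right-hand side has modulus $|\sum_ju(x_j)-\one_{l=0}|$, up to $o(1)$ in $\mathrm L^1$, where
$$u(x)=\frac{\E^{2\I\pi lx}}H\int_0^H\phi(x-h)\dd h.$$
We have $\int u=\one_{l=0}+O(1/H)$. By (PC),
$$\lim_{T\to\infty}\esper\left[\Big|\sum_ju(x_j)-\int u\Big|^2\right]=\int|u|^2-\iint u(x)\overline{u(x')}\,\frac{\sin^2\pi(x-x')}{\pi^2(x-x')^2}\dd x\dd x'\le\frac2H.$$
We let $H$ go to infinity, and we conclude by Weyl's criterion, since $\esper[w(\tau)]\to\frac12$.
\end{proof}

\subsection{Density of the values}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
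We may assume $g\ge0$. On the critical line, $|Z'|\le|\zeta'|\le|Z'|+\theta'|Z|$. By (S1), the bounded variable $g(\zeta(\frac12+\I\tau))\,|Z(\tau)|$ goes to $0$ in probability. So we may replace $|\zeta'|$ by $|Z'|$. Set $g_0(\vartheta)=\int_\R g(r\E^{-\I\vartheta})\dd r$. In polar coordinates, the claimed limit is $\frac1{2\pi}\int_0^\pi g_0$. By Proposition \ref{prop:directions}, it suffices to prove that
\begin{equation}
\int_T^{2T}g(Z\E^{-\I\theta})\,|Z'|\dd t=\sum_{\gamma\text{ high}}g_0(\theta(\gamma))+o(M).\label{eq:length}
\end{equation}

Let $\gamma$ be a high ordinate and $J_\gamma=[\gamma-\delta d,\gamma+\delta d]$. At the two ends of $J_\gamma$, the function $Z$ has opposite signs and modulus at least $1/\delta$. Moreover $\theta=\theta(\gamma)+O(\delta)$ on $J_\gamma$. So $J_\gamma$ contributes at least $g_0(\theta(\gamma))-o(1)$, uniformly in $\gamma$. These intervals are disjoint. This gives the lower bound in \eqref{eq:length}, which already implies the density of the curve.

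For the upper bound, we use the fact that $Z'$ has at most $(1+o(1))M$ zeros in $[T,2T]$. Indeed, write the functional equation as $\zeta(s)=\lambda(s)\zeta(1-s)$. The zeros of $Z'$ give zeros of $Z_1=\zeta'-\frac{\lambda'}{2\lambda}\zeta$ on the critical line. We have $Z_1(s)=-\lambda(s)Z_1(1-s)$, and $\Re Z_1(2+\I t)\ge1$ for large $t$. So the proof of the Riemann--von Mangoldt formula applies to $Z_1$; see \cite{CG85}.

Cut $[T,2T]$ at the zeros of $Z'$. The function $Z$ is monotone on each piece. Hence each piece contributes $O(1)$ to \eqref{eq:length} and contains at most one zero of $Z$. By Proposition \ref{prop:directions}, all but $o(M)$ pieces contain a high or a low ordinate. Also, all but $O(\delta M)$ pieces have length at most $d/(2\delta)$. On such a piece with a low ordinate, $|Z|\le\delta$, and the contribution is $O(\delta)$. On a piece with a high ordinate $\gamma$, we have $|Z|\ge1/\delta$ outside $J_\gamma$, and the contribution is at most $g_0(\theta(\gamma))+o(1)$.
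\end{proof}

\subsection{Signs and \texorpdfstring{$a$}{a}-points}

\begin{proof}[Proof of Theorem \ref{thm:apoints}]
We apply \eqref{eq:vdc} to $F=\E^{\I\kk{Y}}$, with $\kappa\neq0$ fixed. If $\|\kappa\|>0$, the mean square of the average goes to $0$ when $T$ and then $H$ go to infinity, by Proposition \ref{prop:decay}. If $\kappa=(0,2l)$, then $F=\E^{-2\I l\theta}$, and the same holds by \eqref{eq:theta}. Thus
\begin{equation}
\esper\big[\E^{\I\kk{Y(\tau)}}\big]\to0\qquad;\qquad\esper\big[w(\tau)\,\E^{\I\kk{Y(\tau)}}\big]\to0.\label{eq:weyl}
\end{equation}
This gives the equidistribution of $X(\tau)$. The same argument applies to $F=\mathrm{sgn}\,Z=\E^{\I\pi S+\I\theta}$. Indeed, by \eqref{eq:theta}, its correlations have asymptotically the same modulus as those of $\E^{\I\pi S}$. This proves (2).

Now write $a=|a|\E^{\I\varphi}$. Let $t_l$ be the points of $[T,2T]$ with $\theta(t_l)=l\pi-\varphi$, $l\in\Z$, and let $r_l=(-1)^lZ(t_l)$. There are $(1+o(1))M$ such points, and $\zeta(\frac12+\I t_l)=r_l\E^{\I\varphi}$. Denote by $\mathcal N^+$ and $\mathcal N^0$ the numbers of solutions of $\zeta(s)=a$ with $T<\Im s\le2T$ which lie to the right of the critical line and on it. The solutions on the line are simple, since $|\zeta'|\ge\theta'|Z|$ there. They correspond to the indices with $r_l=|a|$.

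The curve meets the half-line $\{ra,\,r>1\}$ exactly at the times $t_l$ with $r_l>|a|$. At such a time, the derivative of $\Im(\E^{-\I\varphi}\zeta)=-Z\sin(\theta+\varphi)$ is $-\theta'r_l<0$, so every crossing is clockwise. We apply the argument principle to $\zeta-a$ on $[\frac12,\sigma_a]\times[T,2T]$, with $\sigma_a$ a large constant, indenting the contour around the solutions on its boundary. The right side contributes $O(T)$, and the horizontal sides contribute $O(\log T)$ by Jensen's formula. Hence
\begin{equation}
\mathcal N^+=\#\{l:\,r_l>|a|\}+O(\mathcal N^0+T).\label{eq:winding}
\end{equation}

Fix $\eta\in(0,\frac14)$ and let $I_l=\{t:\,|\theta(t)-\theta(t_l)|\le\pi\eta\}$, an interval of length $(2\eta+o(1))d$. Call $l$ \emph{good} if no ordinate satisfies $|\theta(\gamma)-\theta(t_l)|\le2\pi\eta$, and if $I_l$ contains a high or a low point. By Proposition \ref{prop:directions} and Lemma \ref{lem:highlow}, all but $O(\eta M)$ indices are good when $T$ is large. For a good index, $|r_l|\ge1/\delta$ or $|r_l|\le\delta$. Therefore $\mathcal N^0=O(\eta M)$.

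Let $\mathcal A$ be the set of $t\in[T,2T]$ such that $w(t)=1$ and $\pi S(t)$ is within $\pi\eta$ of $\varphi$ modulo $2\pi$. By \eqref{eq:weyl}, its measure is $(\frac\eta2+o(1))T$. Up to end effects, $\mathcal A$ is covered by the intervals $I_l$. If $l$ is good, then $Z$ has a constant sign on $I_l$, and a high or low point of $I_l$ belongs to $\mathcal A$ if and only if $r_l>|a|$. Consequently,
$$\frac{\eta T}2=2\eta d\,\big(\#\{l:\,r_l>|a|\}+O(\eta M)\big)+o(T).$$
We insert this in \eqref{eq:winding} and let $\eta$ go to $0$. We obtain $\mathcal N^0=o(M)$ and $\mathcal N^+=(\frac14+o(1))M$. By Landau's theorem \cite{BLL13}, the total number of solutions with $T<\Im s\le2T$ is $(1+o(1))M$. This proves (1).
\end{proof}

\end{document}
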